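\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=20mm, bottom=20mm, left=25mm, right=25mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Simultaneous approximation constants in $\R^n$]{Lower bounds and asymptotics for simultaneous approximation constants in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

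\begin{abstract}
This paper studies the best constant in Dirichlet's theorem on simultaneous approximation when the dimension is large. Let $\norm\cdot$ be the maximum norm, and let $c_n$ be the supremum over $\xi\in\R^n$ of $\liminf_{q\to\infty}q\min_{p\in\Z^n}\norm{q\xi-p}^n$. Dirichlet's theorem gives $c_n\le1$, whereas the classical lower bounds, which come from number fields, are exponentially small. We prove that $c_n\ge\exp(-130\,n^{4/5}\log n)$ for all large $n$. Hence $c_n^{1/n}$ tends to $1$: the constant $1$ in the inequality $\norm{q\xi-p}<q^{-1/n}$ is asymptotically optimal. The vector $\xi$ is the sum of a series whose partial sums are rational points with prescribed lattices. These lattices are modelled on an increasing sequence of dense lattice packings of cubes, which we define by congruences along the edges of a graph.
\end{abstract}

\maketitle

\section{Introduction}

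Simultaneous Diophantine approximation starts with Dirichlet's theorem: for every $\xi\in\R^n$, the inequality
\[\norm{q\xi-p}<q^{-1/n}\]
has infinitely many solutions $(p,q)\in\Z^n\times\Z_{\ge1}$. Here and below, $\norm\cdot$ is the maximum norm. The exponent $1/n$ is known to be optimal. Our subject is the constant in front of it, whose study goes back to Hurwitz, Minkowski and Furtw\"angler.

For $\xi\in\R^n$, let
\[c(\xi)=\liminf_{q\to+\infty}\ q\min_{p\in\Z^n}\norm{q\xi-p}^n.\]
The \emph{simultaneous approximation constant} of $\R^n$ is $c_n=\sup_{\xi\in\R^n}c(\xi)$. Thus $\gamma_n=c_n^{1/n}$ is the infimum of the numbers $\gamma$ for which Dirichlet's theorem remains true with $\gamma q^{-1/n}$ on the right-hand side.

This constant has two other descriptions. Let $c_n'$ be the supremum over $\xi\in\R^n$ of
\[\liminf_{x\in\Z^n,\ \norm x\to+\infty}\ \norm x^n\min_{p\in\Z}\abs{x_1\xi_1+\cdots+x_n\xi_n-p},\]
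and let $\Delta_n$ be the infimum of the covolumes of the lattices of $\R^n\times\R$ all of whose non-zero points $(x,t)$ satisfy $\abs t\norm x^n\ge1$. The following result is proved in \cite{davenport55}.

\begin{theorem}[Davenport, 1955]\label{th_davenport}
For every $n\ge1$, one has $c_n=c_n'=1/\Delta_n$.
\end{theorem}

The only known value is Hurwitz's $c_1=1/\sqrt5$. For $n=2$ one has $2/7\le c_2\le64/169$ (see \cite{cassels55} and \cite{nowak81}). In arbitrary dimension, Minkowski proved that $\gamma_n\le n/(n+1)$. This was improved by Blichfeldt \cite{blichfeldt14} and by Spohn \cite{spohn68}, whose upper bound for $c_n$ tends to $1/\pi$. In the other direction, Furtw\"angler \cite{furtwangler27} showed that $c_n\ge\abs D^{-1/2}$ whenever $D$ is the discriminant of a real number field of degree $n+1$. His method has been refined several times (see \cite{cassels55}, \cite{davenport55}, \cite{cusick80}, \cite{krass85} and the survey \cite{nowak16}). Recent work concerns the set of all values $c(\xi)$: its closure is the interval $[0,c_n]$ if $n\ge2$ \cite{kleinbock26}, and it contains an interval starting at $0$ if $n=2$ \cite{cwz26}.

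Discriminants grow at least exponentially with the degree, and all the lower bounds for $c_n$ that we know of are exponentially small. They leave open the asymptotic behaviour of $\gamma_n$. In particular, they do not decide whether Dirichlet's theorem can be improved by a fixed factor $\gamma<1$ in all dimensions. The main result of this paper and its corollary settle this problem.

\begin{theorem}\label{th_main}
For every sufficiently large $n$, one has
\[c_n\ge\exp\big(-130\,n^{4/5}\log n\big).\]
\end{theorem}

\begin{corollary}\label{cor_main}
For every sufficiently large $n$, one has $1-130\,n^{-1/5}\log n\le\gamma_n\le1$. Consequently,
\[\lim_{n\to+\infty}c_n^{1/n}=\lim_{n\to+\infty}(c_n')^{1/n}=\lim_{n\to+\infty}\Delta_n^{1/n}=1.\]
\end{corollary}

Theorem \ref{th_main} follows from two results about increasing sequences of lattices. Let $(e_i)$ be the canonical basis of $\R^m$ and $(e_i^*)$ its dual basis. For a lattice $L$ of $\R^m$, let $\det L$ be its covolume and $L^*$ the group of linear forms taking integer values on $L$. Given real numbers $\rho>1$ and $A\ge1$, let us call \emph{$(\rho,A)$-chain} of $\R^m$ a sequence of lattices $L_0\subset L_1\subset L_2\subset\cdots$ such that, for all $k\ge0$:
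\begin{itemize}
\item[(C1)] the group $L_{k+1}/L_k$ is cyclic of order $\rho^m$;
\item[(C2)] every non-zero $x\in L_k$ satisfies $\norm x\ge\rho^{-k}$;
\item[(C3)] for every $i\in\{1,\ldots,m\}$, there exist $\alpha,\beta\in(0,A]$ such that $\alpha\rho^{-k}e_i\in L_k$ and $\beta\rho^ke_i^*\in L_k^*$.
\end{itemize}
By (C1) and (C2), each $L_k$ gives a packing of cubes of side $\rho^{-k}$ with density $1/\det L_0$. The first result turns a chain into a badly approximable vector of a larger space.

\begin{theorem}\label{th_transfer}
There exists an absolute constant $n_0$ with the following property. Let $(L_k)_{k\ge0}$ be a $(\rho,A)$-chain of $\R^m$, let $s\ge1$ be an integer and let $n=m+s$. If $n\ge n_0$ and $\rho^{s/2}\ge An^{16}$, then there exists $\xi\in\R^n$ such that
\[c(\xi)\ge\frac1{\rho^{m+4s^2}\det L_0}.\]
\end{theorem}

The second result provides chains for which $\rho$ is close to $1$ and $\det L_0$ is subexponential in $m$.

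\begin{theorem}\label{th_chain}
Let $K$ be a sufficiently large integer, $\ell\in\{1,\ldots,2K^3\}$ and $m=K^2\ell$. There exist a real number $P\in[m^9,2m^9]$ and a $(P^{1/K},P^{10K})$-chain of $\R^m$ such that
\[\det L_0\le6P^{12K^4}.\]
\end{theorem}

Our construction resembles one in E.~Joseph's work on approximation exponents of subspaces. In Section 4 of \cite{joseph21}, a subspace is defined by a lacunary series. A coprimality condition on the digits gives the integer lattice of each truncation exactly, and any other rational subspace is compared with the truncation suited to its height. The example is then carried to a larger space. We deal with constants instead of exponents, so the ratio of two consecutive heights has to be $e^{o(n)}$. At this pace each term of the series disturbs the lattices of the later truncations, and we use the $s$ additional coordinates to correct the disturbance. No statement of \cite{joseph21} is needed in the proofs.

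The lattice $\Z^n+\Z\xi$ of a rational point $\xi$ is a standard tool (see for instance \cite{cc16}), and so is the inductive construction of a vector from its rational approximations (see for instance \cite{as13}). The other borrowed ideas are credited where they are used.

Section \ref{sec_lemmas} describes how the lattice of a rational point changes when one term is added to the series. In Section \ref{sec_transfer} we deduce Theorem \ref{th_main} from Theorems \ref{th_transfer} and \ref{th_chain}, and then prove Theorem \ref{th_transfer}. Section \ref{sec_chain}, which is independent of the others, contains the proof of Theorem \ref{th_chain}.

\section{Some results about rational points and their lattices}\label{sec_lemmas}

Vectors are written as columns and linear forms as rows, so that $g\chi$ is the matrix of $x\mapsto\chi(x)g$. Linear forms and matrices carry the operator norms associated with $\norm\cdot$.

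Let $\Lambda$ be a lattice of $\R^n$. Let us call \emph{realisation} of $\Lambda$ a quadruple $(\xi,Q,h,\chi)$, where $\xi\in\R^n$, $Q>0$, $h\in\GL_n(\R)$ and $\chi$ is a linear form on $\R^n$, such that
\begin{equation}\label{eq_realisation}
\big\{(q\xi-p,\ q):(p,q)\in\Z^n\times\Z\big\}=\big\{\big(hx,\ Q(\chi(x)+j)\big):(x,j)\in\Lambda\times\Z\big\}.
\end{equation}
In this situation $\xi$ is a rational point with denominator $Q$, and $\Z^n+\Z\xi=h\Lambda$.

\begin{lemma}\label{lem_basic}
Let $(\xi,Q,h,\chi)$ be a realisation of $\Lambda$.
\begin{itemize}
\item[(i)] One has $Q\abs{\det h}\det\Lambda=1$.
\item[(ii)] If $(p,q)\in\Z^n\times\Z$ and $0<q<Q$, then $q\xi-p$ is a non-zero vector of $h\Lambda$.
\item[(iii)] If $\sigma\in\GL_n(\R)$ and $\sigma\Lambda=\Lambda$, then $(\xi,Q,h\sigma,\chi\sigma)$ is a realisation of $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), compare the covolumes of the two sides of \eqref{eq_realisation}. For (ii), notice that $x=0$ forces $q\in Q\Z$. For (iii), replace $x$ by $\sigma x$ in \eqref{eq_realisation}.
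\end{proof}

Now let $\Lambda\subset\Lambda'$ be two lattices and $R=[\Lambda':\Lambda]$. A \emph{link} from $\Lambda$ to $\Lambda'$ is a pair $(g,\varphi)\in\Lambda'\times\Lambda^*$ such that
\[\varphi(g)\in\frac1R+\Z.\]
For such a pair, $jg\in\Lambda$ implies $R\mid j$, so $g$ generates $\Lambda'/\Lambda$. Conversely, if $\Lambda'/\Lambda$ is cyclic then a link exists, because $\Lambda^*/(\Lambda')^*$ is the character group of $\Lambda'/\Lambda$. A link remains a link if one adds a vector of $\Lambda$ to $g$, or an element of $(\Lambda')^*$ to $\varphi$.

The vectors $g$ will be the digits of our series. The next lemma gives the exact effect of one digit.

\begin{lemma}\label{lem_step}
Let $(\xi,Q,h,\chi)$ be a realisation of $\Lambda$, let $(g,\varphi)$ be a link from $\Lambda$ to $\Lambda'$, and let $R=[\Lambda':\Lambda]$. Assume that $\tau=\chi(g)<1$. Then the formulas
\begin{align*}
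\xi'&=\xi+\frac{hg}{(1-\tau)Q},& Q'&=(1-\tau)RQ,\\
h'&=h\Big(I+\frac{g\chi}{1-\tau}\Big),& \chi'&=\varphi+\frac\chi{(1-\tau)R}
\end{align*}
define a realisation $(\xi',Q',h',\chi')$ of $\Lambda'$, and $\det h'=(1-\tau)^{-1}\det h$.
\end{lemma}

\begin{proof}
The last assertion holds because $\det(I+g\chi/(1-\tau))=1+\tau/(1-\tau)$. Let us check that the relations
\[x'=x+jg,\qquad j=R(\varphi(x')+j')\]
define a bijection between the pairs $(x,j)\in\Lambda\times\Z$ and the pairs $(x',j')\in\Lambda'\times\Z$. Given $(x,j)$, one has $\varphi(x')\in j/R+\Z$, so $j'$ is an integer. Given $(x',j')$, choose $j_0\in\Z$ with $x'\in j_0g+\Lambda$. Then $j$ is an integer congruent to $j_0$ modulo $R$, so $x=x'-jg\in\Lambda$.

Let $(p,q)$ correspond to $(x,j)$ in \eqref{eq_realisation}. Since $\chi(x)=\chi(x')-j\tau$, one has
\[q=Q\big(\chi(x')+(1-\tau)j\big)=Q'\big(\chi'(x')+j'\big)\]
and
\[q\xi'-p=hx+\frac q{(1-\tau)Q}\,hg=hx+\Big(\frac{\chi(x')}{1-\tau}+j\Big)hg=h'x'.\]
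This is \eqref{eq_realisation} for $\Lambda'$ and the new quadruple.
\end{proof}

\section{Inclusion of a chain in a larger space}\label{sec_transfer}

We begin in Subsection \ref{subsec_bounds} with the consequences of Theorems \ref{th_transfer} and \ref{th_chain} for $c_n$. Subsection \ref{subsec_two} contains two lemmas, and Theorem \ref{th_transfer} is proved in Subsection \ref{subsec_proof}.

\subsection{Improvement on the lower bounds}\label{subsec_bounds}

\begin{proof}[Proof of Theorem \ref{th_main}]
Let $n$ be large, and let
\[K=\lfloor n^{1/5}\rfloor,\qquad\ell=\lfloor n/K^2\rfloor-22,\qquad m=K^2\ell,\qquad s=n-m.\]
Then $1\le\ell\le2K^3$, $22K^2\le s<23K^2$ and $m\ge n/2$. Theorem \ref{th_chain} gives a $(\rho,A)$-chain of $\R^m$ with $\rho=P^{1/K}$ and $A=P^{10K}$. Since $\rho^{s/2}\ge P^{11K}\ge An^{16}$, Theorem \ref{th_transfer} applies and yields
\begin{align*}
\log\frac1{c_n}&\le\Big(\frac{m+4s^2}K+12K^4\Big)\log P+\log6\\
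&\le(14K^4+2116K^3)(9\log n+\log2)+\log6.
\end{align*}
The last expression is equivalent to $126\,n^{4/5}\log n$ as $n\to+\infty$.
\end{proof}

Corollary \ref{cor_main} follows from Theorem \ref{th_main}, the inequality $e^{-t}\ge1-t$, Dirichlet's theorem and Theorem \ref{th_davenport}. This is the only use of Theorem \ref{th_davenport}.

\subsection{Two lemmas for the proof of Theorem \ref{th_transfer}}\label{subsec_two}

The first lemma provides the initial term of the series. Approximations of this kind go back to \cite{davenport55}, and the device of rounding a triangular matrix and adding a diagonal of ones appears in \cite{svc11}.

\begin{lemma}\label{lem_start}
Let $\Lambda$ be a lattice of $\R^n$ containing a non-zero multiple of each $e_i$. Let $\Omega$ be a diagonal matrix with positive diagonal entries, and let $\delta>0$. Then $\Lambda$ has a realisation $(\xi,Q,\mu\Omega u,\chi)$ with $\mu>0$, $u\in\SL_n(\R)$, $\norm{u-I}\le\delta$ and $\norm\chi\le\delta$.
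\end{lemma}

\begin{proof}
The hypothesis allows us to write $\Lambda=B\Z^n$ with $B$ upper triangular. For $t>0$, let $U$ be the integer matrix obtained from the upper triangular matrix $t(\Omega B)^{-1}$ by taking the integer part of each entry, and then putting $1$ in the positions $(i+1,i)$. One has $BU/t\to\Omega^{-1}$ as $t\to+\infty$. So for $t$ large, $U$ is invertible, and $h=(BU)^{-1}$ satisfies $th\to\Omega$.

The lattice $\Lambda_-=BU\Z^n$ has index $\abs{\det U}$ in $\Lambda$, and $(0,1,h,0)$ is a realisation of $\Lambda_-$. Deleting the first row and the last column of $U$ leaves a triangular matrix with ones on its diagonal, so
\[e_n^*hBe_1=e_n^*U^{-1}e_1=\pm\frac1{\det U}.\]
Hence $(Be_1,\pm e_n^*h)$ is a link from $\Lambda_-$ to $\Lambda$ for a suitable sign. Lemma \ref{lem_step} gives a realisation of $\Lambda$ of the form $(\xi,Q,h,\pm e_n^*h)$. Since $th\to\Omega$, it has the required properties when $t$ is large.
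\end{proof}

The second lemma will be used to correct the errors. For $i\ne j$, let $T_{ij}(t)=I+te_ie_j^*$. Given $m\in\{1,\ldots,n-1\}$, let us say that the pair $(i,j)$ is \emph{mixed} if exactly one of $i$ and $j$ is at most $m$.

\begin{lemma}\label{lem_elementary}
Let $n$ be large enough, $m\in\{1,\ldots,n-1\}$, and $u\in\SL_n(\R)$ with $\norm{u-I}\le n^{-10}$. Then $u^{-1}$ is a product of at most $4n^2$ matrices $T_{ij}(t)$ with $(i,j)$ mixed and $\abs t\le n^{-4}$.
\end{lemma}

\begin{proof}
It is enough to decompose $u$. Let $\delta=n^{-10}$, and apply Gaussian elimination to $u$ with the pivots on the diagonal. As long as the entries of the remaining block are within $2\delta$ of those of the identity, one elimination step changes them by at most $8\delta^2$. Since $8n\delta^2\le\delta$, they stay within $2\delta$ throughout. So $u$ is the product of $n(n-1)$ matrices $T_{ij}(t)$ with $\abs t\le3\delta$ and of one diagonal matrix of determinant $1$, whose diagonal entries $d_i$ satisfy $\abs{d_i-1}\le2\delta$.

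If $(i,j)$ is not mixed, choose $k$ such that $(i,k)$ and $(k,j)$ are mixed, write $t=ab$ with $\abs a=\abs b$, and use
\[T_{ij}(t)=T_{ik}(a)T_{kj}(b)T_{ik}(-a)T_{kj}(-b).\]

Let $D_{ij}(\lambda)$ be the diagonal matrix with $\lambda$ in position $i$, $\lambda^{-1}$ in position $j$, and $1$ elsewhere. The mixed pairs form a connected graph on $\{1,\ldots,n\}$. Removing the leaves of a spanning tree one at a time, we write the diagonal factor as a product of $n-1$ matrices $D_{ij}(\lambda)$, where $(i,j)$ is mixed and $\lambda$ is a product of at most $n$ of the $d_k$. Thus $\abs{\lambda-1}\le3n\delta$. Writing $\lambda=1+ab$ with $\abs a=\abs b$, one has
\[D_{ij}(\lambda)=T_{ij}(a)T_{ji}(b)T_{ij}(-a/\lambda)T_{ji}(-b\lambda).\]
We have used at most $4n^2$ factors, whose parameters are at most $2\sqrt{3n\delta}\le n^{-4}$ in absolute value.
\end{proof}

\subsection{Proof of Theorem \ref{th_transfer}}\label{subsec_proof}

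In Lemma \ref{lem_step}, the matrix $h$ is disturbed by a term of size about $\norm g\norm\chi$, and $\chi$ is close to the form $\varphi$ of the previous link. Between two steps of the chain, we insert a step in one of the additional coordinates, for which both $g$ and $\varphi$ are very small. This makes every disturbance small. Lemma \ref{lem_elementary} then prevents the disturbances from accumulating.

\begin{proof}[Proof of Theorem \ref{th_transfer}]
Throughout the proof, $n$ is larger than a suitable absolute constant. Let
\[W=\rho^{s/2}\ge An^{16}.\]
We identify $\R^m$ with the span of $e_1,\ldots,e_m$ in $\R^n$, and we extend its linear forms by zero on $e_{m+1},\ldots,e_n$. Let $\Omega$ be the diagonal matrix whose first $m$ diagonal entries are $1$ and whose last $s$ diagonal entries are $W$. \medskip

First, let us extend the chain to $\R^n$. For $k\in\Z$, let $\iota(k)$ be the element of $\{m+1,\ldots,n\}$ congruent to $k$ modulo $s$. Let $y_k=W^{-1}\rho^{-k}$ for $-s\le k<0$, and for $k\ge0$ let
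\[S_k=\lfloor W\rho^ky_{k-s}\rfloor,\qquad y_k=y_{k-s}/S_k.\]
Since $\rho^s=W^2$, an induction gives
\begin{equation}\label{eq_y}
W^{-1}\rho^{-k}\le y_k\le2W^{-1}\rho^{-k}\quad(k\ge-s),\qquad W^2/2\le S_k\le2W^2\quad(k\ge0).
\end{equation}
In particular $y_{k-s}\ge W\rho^{-k}$. For $k\ge0$, let
\[Z_k=\bigoplus_{j=k-s}^{k-1}\Z\,y_je_{\iota(j)},\qquad\Lambda_{2k}=L_k\oplus Z_k,\qquad\Lambda_{2k+1}=L_k\oplus Z_{k+1}.\]
The lattices $\Lambda_N$ form an increasing sequence, and the indices $R_N=[\Lambda_{N+1}:\Lambda_N]$ are $R_{2k}=S_k$ and $R_{2k+1}=\rho^m$. All of them are at least $2$.

Let us choose a link $(g_N,\varphi_N)$ from $\Lambda_N$ to $\Lambda_{N+1}$. For $N=2k$, take $g_N=y_ke_{\iota(k)}$ and $\varphi_N=y_{k-s}^{-1}e_{\iota(k)}^*$. For $N=2k+1$, take a link from $L_k$ to $L_{k+1}$, which exists by (C1). Using (C3), reduce the coordinates of its vector modulo $L_k$ and those of its form modulo $L_{k+1}^*$. We obtain
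\begin{equation}\label{eq_links}
\begin{aligned}
\norm{g_{2k}}&\le2W^{-1}\rho^{-k},&\qquad\norm{\varphi_{2k}}&\le W^{-1}\rho^k,\\
\norm{g_{2k+1}}&\le A\rho^{-k},&\norm{\varphi_{2k+1}}&\le nA\rho^{k+1}.
\end{aligned}
\end{equation}

The lattices $\Lambda_N$ have many automorphisms close to the identity.

\begin{claim}\label{claim_auto}
Let $(i,j)$ be a mixed pair and $t\in\R$. Among any $2s$ consecutive non-negative integers, there is an $N$ such that $T_{ij}(t')\Lambda_N=\Lambda_N$ for some $t'$ with $\abs{t'-t}\le2n^{-16}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_auto}]
If $ae_i\in\Lambda_N$ and $be_j^*\in\Lambda_N^*$, then $T_{ij}(t')\Lambda_N=\Lambda_N$ for all $t'\in ab\Z$. So it suffices to find such $a,b>0$ with $ab\le2A/W$.

If $i\le m<j$, take $N=2k$ with $\iota(k)=j$. Then (C3) gives $a\le A\rho^{-k}$, and $b=y_{k-s}^{-1}\le W^{-1}\rho^k$ is suitable. If $j\le m<i$, take $N=2k+1$ with $\iota(k)=i$. Then $a=y_k\le2W^{-1}\rho^{-k}$ is suitable, and (C3) gives $b\le A\rho^k$. In both cases the admissible values of $N$ form a residue class modulo $2s$.
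\end{proof}

Now, let us construct the partial sums of the series.

\begin{claim}\label{claim_sequence}
There exist realisations $(\xi_N,Q_N,\mu_N\Omega u_N,\chi_N)$ of the lattices $\Lambda_N$, with $\mu_N>0$ and $u_N\in\SL_n(\R)$, and real numbers $\tau_N$, such that for all $N\ge0$:
\begin{gather}
\abs{\tau_N}\le n^{-14},\qquad Q_{N+1}=(1-\tau_N)R_NQ_N,\qquad\mu_{N+1}=(1-\tau_N)^{-1/n}\mu_N,\label{eq_Q}\\
\norm{u_N-I}\le\frac1n,\qquad\norm{\xi_{N+1}-\xi_N}\le2AW\rho^{-\lfloor N/2\rfloor}\frac{\mu_N}{Q_N}.\label{eq_u}
\end{gather}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_sequence}]
We will also maintain the bounds
\begin{equation}\label{eq_chi}
\norm{\chi_{2k}}\le2nA\rho^k,\qquad\norm{\chi_{2k+1}}\le2W^{-1}\rho^k.
\end{equation}
Lemma \ref{lem_start} gives a realisation of $\Lambda_0$ satisfying \eqref{eq_chi} and $\norm{u_0-I}\le n^{-10}$.

Let us describe one step. Assume that the realisation of $\Lambda_N$ is constructed and satisfies \eqref{eq_chi}. Let $\sigma_N\in\SL_n(\R)$ be a matrix, to be chosen below, such that $\sigma_N\Lambda_N=\Lambda_N$ and $\norm{\sigma_N-I}\le2n^{-4}$. Let $\tilde\chi_N=\chi_N\sigma_N$ and $\tau_N=\tilde\chi_N(g_N)$. For both parities of $N$, Inequalities \eqref{eq_links} and \eqref{eq_chi} give
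\begin{equation}\label{eq_small}
\abs{\tau_N}\le\norm{\tilde\chi_N}\norm{g_N}\le8nA/W\le8n^{-15}.
\end{equation}
Apply Lemma \ref{lem_basic}(iii) with $\sigma_N$, and then Lemma \ref{lem_step} with $(g_N,\varphi_N)$. This gives a realisation of $\Lambda_{N+1}$ satisfying \eqref{eq_Q}, with
\begin{equation}\label{eq_xi}
\xi_{N+1}=\xi_N+\frac{\mu_N\Omega u_N\sigma_Ng_N}{(1-\tau_N)Q_N}
\end{equation}
and $u_{N+1}=u_NM_N$, where
\[M_N=(1-\tau_N)^{1/n}\,\sigma_N\Big(I+\frac{g_N\tilde\chi_N}{1-\tau_N}\Big)\in\SL_n(\R).\]
By \eqref{eq_small}, $\norm{M_N-\sigma_N}=O(n^{-15})$ with an absolute implied constant. Moreover,
\[\norm{\chi_{N+1}}\le\norm{\varphi_N}+4\norm{\chi_N}/R_N.\]
The right-hand side is at most $W^{-1}\rho^k+16nAW^{-2}\rho^k$ if $N=2k$, and at most $nA\rho^{k+1}+4W^{-1}\rho^k$ if $N=2k+1$. So \eqref{eq_chi} holds at rank $N+1$, whatever the choice of $\sigma_N$.

We choose the $\sigma_N$ by blocks of $b=8n^2s\le8n^3$ consecutive indices. Let $N_0$ be a multiple of $b$, and assume that $\norm{u_{N_0}-I}\le n^{-10}$, which is true for $N_0=0$. Lemma \ref{lem_elementary} writes $u_{N_0}^{-1}$ as a product of at most $4n^2$ factors. Cut the block $\{N_0,\ldots,N_0+b-1\}$ into $4n^2$ intervals of length $2s$. If the $\nu$-th factor is $T_{ij}(t)$, apply Claim \ref{claim_auto} in the $\nu$-th interval to obtain $N$ and $t'$, and let $F_N=T_{ij}(t)$ and $\sigma_N=T_{ij}(t')$. For all the other indices of the block, let $F_N=\sigma_N=I$. Then
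\[u_{N_0}F_{N_0}\cdots F_{N_0+b-1}=I\qquad\text{and}\qquad\norm{M_N-F_N}\le n^{-14}.\]

The sums of the $\norm{F_N-I}$ and of the $\norm{M_N-I}$ over the block are both at most $5n^{-2}$. Hence any product of consecutive matrices $F_N$, or of consecutive matrices $M_N$, from the block is within $\exp(5n^{-2})-1$ of $I$. This gives $\norm{u_N-I}\le1/n$ on the whole block. Replacing the $M_N$ by the $F_N$ one at a time, we also get
\begin{align*}
\norm{u_{N_0+b}-I}&=\norm{u_{N_0}(M_{N_0}\cdots M_{N_0+b-1}-F_{N_0}\cdots F_{N_0+b-1})}\\
&\le2bn^{-14}\le n^{-10}.
\end{align*}
So the construction continues with the next block.

The second inequality of \eqref{eq_u} now follows from \eqref{eq_xi}, because $\norm\Omega=W$ and $\norm{g_N}\le A\rho^{-\lfloor N/2\rfloor}$.
\end{proof}

Let $\lambda_k=\mu_{2k}\rho^{-k}$. The next claim shows that the lattice of $\xi_{2k}$ gives a dense packing of cubes of side almost $\lambda_k$.

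\begin{claim}\label{claim_packing}
Let $k\ge0$. Every non-zero vector of $\mu_{2k}\Omega u_{2k}\Lambda_{2k}$ has norm at least $(1-1/n)\lambda_k$, and
\[Q_{2k}\lambda_k^n\ge\frac1{(2W^2)^s\det L_0}.\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_packing}]
By \eqref{eq_y}, the numbers $y_j$ which define $Z_k$ lie in $[W^{-1}\rho^{-k},2W\rho^{-k}]$. Let $x\in\Lambda_{2k}\setminus\{0\}$, and let $i$ be such that $\abs{x_i}=\norm x$. By \eqref{eq_u}, the $i$-th coordinate of $u_{2k}x$ has absolute value at least $(1-1/n)\norm x$. If $i\le m$, the component of $x$ in $L_k$ is non-zero, so $\norm x\ge\rho^{-k}$ by (C2). If $i>m$, then $\norm x\ge W^{-1}\rho^{-k}$, and $\Omega$ multiplies the $i$-th coordinate by $W$. This proves the first assertion.

For the second one, Lemma \ref{lem_basic}(i) gives $Q_{2k}\mu_{2k}^nW^s\det\Lambda_{2k}=1$, and one has $\det\Lambda_{2k}\le\rho^{-km}(2W\rho^{-k})^s\det L_0$.
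\end{proof}

Finally, let us sum the series. By \eqref{eq_Q} and since $R_N\ge2$, the sequence $(Q_N)$ increases to infinity, and $\mu_{N+1}/Q_{N+1}\le\frac23\mu_N/Q_N$. So \eqref{eq_u} shows that $(\xi_N)$ converges to a vector $\xi\in\R^n$ such that
\begin{equation}\label{eq_tail}
\forall k\ge0,\quad\norm{\xi-\xi_{2k}}\le\frac{6AW\lambda_k}{Q_{2k}}.
\end{equation}
Let $p\in\Z^n$ and let $q>Q_0$ be an integer. Let $k$ be the smallest integer such that $Q_{2k}\ge W^2q$. Then $k\ge1$, and \eqref{eq_y} and \eqref{eq_Q} give
\[Q_{2k}\le4W^2\rho^mQ_{2k-2}\le4W^4\rho^mq.\]
Since $0<q<Q_{2k}$, Lemma \ref{lem_basic}(ii), Claim \ref{claim_packing} and Inequality \eqref{eq_tail} yield
\[\norm{q\xi-p}\ge\norm{q\xi_{2k}-p}-q\norm{\xi-\xi_{2k}}\ge\Big(1-\frac1n-\frac{6A}W\Big)\lambda_k\ge\Big(1-\frac2n\Big)\lambda_k.\]
For $n$ large one has $(1-2/n)^n\ge1/8$ and $W\ge64$, so
\[q\norm{q\xi-p}^n\ge\frac{Q_{2k}\lambda_k^n}{32W^4\rho^m}\ge\frac1{32W^4(2W^2)^s\rho^m\det L_0}\ge\frac1{W^{8s}\rho^m\det L_0}.\]
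Since $W^{8s}=\rho^{4s^2}$, the theorem is proved.
\end{proof}

\section{A chain of dense packings of cubes}\label{sec_chain}

This section proves Theorem \ref{th_chain}: for $K$ large, $\ell\le2K^3$ and $m=K^2\ell$, there is a $(P^{1/K},P^{10K})$-chain of $\R^m$ with $P\in[m^9,2m^9]$ and $\det L_0\le6P^{12K^4}$.

\begin{remark}
It has been known since Minkowski that a lattice with a triangular basis whose diagonal entries are equal gives a tiling by cubes. If two such lattices are nested and triangular for the same ordering of the coordinates, the ratio of the sides of the cubes is an integer. Since we want a ratio $\rho$ close to $1$, we change the ordering at each step.
\end{remark}

The coordinates will be indexed by the vertices of a graph, and each edge will impose a congruence between its two ends. Modules of this kind are known as generalised splines, and their triangular structure is studied in \cite{gtv16}. In any ordering of the vertices, the first non-zero coordinate of a vector is divisible by the moduli of the edges which join it to earlier vertices. So one lattice has no non-zero point in many boxes of different shapes. We choose the moduli so that $K$ of these boxes follow the growth of the denominators. The graph is modelled on the grid and lines of small integer slope which Elekes used in incidence geometry (see \cite{elekes02}).

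To choose the moduli we use Ingham's theorem \cite{ingham37}: the number of primes in $[x,x+x^{2/3}]$ is equivalent to $x^{2/3}/\log x$ as $x\to+\infty$. In particular, if $m$ is large enough, then
\begin{equation}\label{eq_ingham}
\forall x\ge m^9,\quad[x,(1+m^{-3})x]\text{ contains at least $m^3$ primes.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th_chain}]
Let $V=\{1,\ldots,K^2\}\times\{1,\ldots,\ell\}\subset\Z^2$, and identify $\R^m$ with $\R^V$. Let us call \emph{class} of $(a,b)\in V$ the residue of $a$ modulo $K$. Each class contains $J=m/K$ points. \medskip

First, let us define the denominators. By \eqref{eq_ingham}, there are distinct primes $p_j$, indexed by $j\in\Z/J\Z$, in $[m^9,(1+m^{-3})m^9]$. Let $P$ be their geometric mean and $\rho=P^{1/K}$. Then $P\in[m^9,2m^9]$ and $\rho^m=\prod_jp_j$. Fix a map $\nu\colon V\to\Z/J\Z$ which is bijective on each class. For $v=(a,b)\in V$ and $k\ge0$, let
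\[N_k(v)=\#\{i\in\{1,\ldots,k\}:i\equiv a\bmod K\},\qquad D_k(v)=\prod_{j=1}^{N_k(v)}p_{\nu(v)+j}.\]
The number $N_k(v)-k/K$ lies in $(-1,1)$ and is $K$-periodic in $k$. From $k$ to $k+1$, only the denominators of one class change, and each prime $p_j$ is used exactly once. Thus
\begin{equation}\label{eq_index}
D_k(v)\mid D_{k+1}(v)\qquad\text{and}\qquad\prod_{v\in V}\frac{D_{k+1}(v)}{D_k(v)}=\rho^m.
\end{equation}
Any $J$ consecutive factors of $D_k(v)$ have product $P^J$, and $(1+m^{-3})^J\le1+1/m$. Therefore
\begin{equation}\label{eq_D}
(1+1/m)^{-1}\le D_k(v)P^{-N_k(v)}\le1+1/m.
\end{equation}

Now, let us define the graph. For $i\in\{1,\ldots,K-1\}$, an \emph{edge of slope $i$} is a pair $E=\{(a,b),(a+1,b+i)\}$ of points of $\Z^2$. Its \emph{weight} is
\[w(E)=w_i(a)=P^{2-\{(a-i)/K\}}\in[P,P^2],\]
where the braces in the exponent denote the fractional part. These weights satisfy
\begin{equation}\label{eq_ratio}
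\frac{w_i(a)}{w_i(a-1)}=\begin{cases}P^{1-1/K}&\text{if }a\equiv i\bmod K,\\P^{-1/K}&\text{otherwise.}\end{cases}
\end{equation}
An edge is \emph{inner} if both of its ends are in $V$. There are at most $mK\le m^2$ inner edges. Each $v\in V$ lies on $2(K-1)$ edges; let $d(v)$ be the number of those which are not inner. For each slope $i$ and each sign, at most $\ell+K^2i\le3K^3$ points $v\in V$ satisfy $v\pm(1,i)\notin V$. Hence
\begin{equation}\label{eq_boundary}
\sum_{v\in V}d(v)\le6K^4.
\end{equation}

For $r\in\{0,\ldots,K-1\}$, let $f_r(a,b)=b-(r+\frac12)a$. This function takes distinct values at the two ends of an edge, and we call \emph{$r$-head} of the edge the end where $f_r$ is larger. For $v\in V$, let $\Pi_r(v)$ be the product of the weights of all the edges, inner or not, whose $r$-head is $v$.

\begin{claim}\label{claim_weights}
Let $k\ge0$ and let $r\in\{0,\ldots,K-1\}$ be congruent to $k$ modulo $K$. For every $v\in V$, one has
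\[\Pi_r(v)=\Pi_0(v)P^{N_k(v)}\rho^{-k}.\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_weights}]
From the left end to the right end of an edge of slope $i$, the function $f_r$ changes by $i-r-\frac12$. So the $r$-head is the left end if $i\le r$, and the right end if $i>r$. For $v=(a,b)$, Equation \eqref{eq_ratio} gives
\[\Pi_r(v)=\prod_{i=1}^rw_i(a)\prod_{i=r+1}^{K-1}w_i(a-1)=\Pi_0(v)\prod_{i=1}^r\frac{w_i(a)}{w_i(a-1)}=\Pi_0(v)P^{N_r(v)-r/K}.\]
The claim follows since $N_r(v)-r/K=N_k(v)-k/K$.
\end{proof}

We can now define the lattices. By \eqref{eq_ingham}, each inner edge $E$ can be given a prime
\[\pi_E\in[w(E),(1+m^{-3})w(E)],\]
in such a way that these primes are distinct from each other and from the $p_j$. Let $G_k=\bigoplus_{v\in V}D_k(v)^{-1}\Z e_v$. The $D_k(v)$ are invertible modulo each $\pi_E$, so one can define
\[\Gamma_k=\big\{x\in G_k:x_v\equiv x_{v'}\bmod\pi_E\text{ for every inner edge }E=\{v,v'\}\big\}.\]
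Finally, let
\[\theta_v=\Big(1+\frac1m\Big)\frac{P^{2d(v)}}{\Pi_0(v)}\qquad\text{and}\qquad L_k=\big\{(\theta_vx_v)_{v\in V}:x\in\Gamma_k\big\}.\]
The congruences and the numbers $\theta_v$ do not depend on $k$, and $G_k\subset G_{k+1}$ by \eqref{eq_index}. So $L_k\subset L_{k+1}$.

\begin{claim}\label{claim_C1}
The sequence $(L_k)$ satisfies {\rm(C1)}, and $\det L_0\le6P^{12K^4}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_C1}]
The congruence attached to $E$ defines a subgroup of index $\pi_E$ of $G_k$. These indices are pairwise coprime, so $[G_k:\Gamma_k]=\prod_E\pi_E$ for all $k$. With \eqref{eq_index}, this gives $[L_{k+1}:L_k]=\rho^m$. This integer is squarefree, so the abelian group $L_{k+1}/L_k$ is cyclic.

Every inner edge has its $0$-head in $V$, and all weights are at least $1$. Hence
\[\prod_E\pi_E\le(1+m^{-3})^{m^2}\prod_{v\in V}\Pi_0(v)\le2\prod_{v\in V}\Pi_0(v).\]
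Since $G_0=\Z^V$, Inequality \eqref{eq_boundary} yields
\[\det L_0=\prod_{v\in V}\theta_v\prod_E\pi_E\le2\Big(1+\frac1m\Big)^mP^{12K^4}\le6P^{12K^4}.\qedhere\]
\end{proof}

\begin{claim}\label{claim_C2}
The sequence $(L_k)$ satisfies {\rm(C2)}.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_C2}]
Let $x\in\Gamma_k\setminus\{0\}$, and let $r\in\{0,\ldots,K-1\}$ be congruent to $k$ modulo $K$. Among the points $v\in V$ with $x_v\ne0$, choose one at which $f_r$ is minimal. If $E=\{v,v'\}$ is an inner edge with $r$-head $v$, then $f_r(v')<f_r(v)$, so $x_{v'}=0$. Thus $\pi_E$ divides the non-zero integer $D_k(v)x_v$.

These primes $\pi_E$ are distinct and satisfy $\pi_E\ge w(E)$. The edges which are not inner contribute at most $P^{2d(v)}$ to $\Pi_r(v)$. Therefore $D_k(v)\abs{x_v}\ge\Pi_r(v)P^{-2d(v)}$. With Claim \ref{claim_weights} and Inequality \eqref{eq_D}, we get
\[\theta_v\abs{x_v}\ge\Big(1+\frac1m\Big)\frac{P^{N_k(v)}}{D_k(v)}\,\rho^{-k}\ge\rho^{-k}.\qedhere\]
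\end{proof}

It remains to check (C3) with $A=P^{10K}$. For $v\in V$, one has
\[\frac{\theta_v}{D_k(v)}\Big(\prod_{E\ni v}\pi_E\Big)e_v\in L_k\qquad\text{and}\qquad\frac{D_k(v)}{\theta_v}\,e_v^*\in L_k^*,\]
where the product is taken over the inner edges containing $v$ and is at most $(2P^2)^{2K-2}$. Moreover $P^{-2K}\le\theta_v\le2P^{4K-4}$, and \eqref{eq_D} gives $(2P)^{-1}\le\rho^k/D_k(v)\le2P$. So (C3) holds with
\[\alpha\le2^{2K}P^{8K-7}\le P^{10K}\qquad\text{and}\qquad\beta\le2P^{2K+1}\le P^{10K},\]
which completes the proof.
\end{proof}

\begin{remark}
The exponent $4/5$ comes from balancing two losses. One step of the chain has index $P^{m/K}$, and the boundary of the grid costs a factor $P^{O(K^{3/2}m^{1/2})}$. Theorem \ref{th_main} determines the limit of $c_n^{1/n}$, but it gives neither the order of magnitude of $\log(1/c_n)$ nor any information in small dimension. In particular, we do not know whether $c_n$ tends to $0$.
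\end{remark}

\end{document}
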